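# The sharp tail threshold for the renewal contact process

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the renewal contact process on $\mathbb Z^d$, the recovery times at each site form a renewal process with interarrival law $\mu$. We determine how heavy the tail of $\mu$ must be for the critical infection rate $\lambda_c$ to vanish. If
$$\mu(t,\infty)\asymp\frac1t\exp\Big\{-\sqrt{8d\log 2\,\log t}\,\Big(1-\frac{\kappa}{(\log\log t)^2}\Big)\Big\},$$
then $\lambda_c>0$ if and only if $\kappa\le 1/2$. Each direction needs only a one-sided tail bound. In particular, a finite mean does not imply $\lambda_c>0$ in any dimension, which refutes a conjecture raised by Fontes, Mountford, Ungaretti and Vares. We prove the other half of that conjecture in a stronger, optimal form: $\lambda_c>0$ forces $\int t(\log^+t)^d\,\mu(dt)<\infty$. We also show that $\lambda_c<\infty$ for every non-degenerate $\mu$.

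## 1. Introduction

Let $T$ be a random variable with law $\mu$ on $(0,\infty)$, and put $\bar\mu(t)=\mu(t,\infty)$. Each site of $\mathbb Z^d$ carries a renewal process of *marks* with interarrival law $\mu$, started at time $0$. Each ordered pair of neighbours carries a Poisson process of *arrows* of rate $\lambda>0$. All these processes are independent. Infection is transmitted along arrows, and a site recovers at each of its marks in $(0,\infty)$.

This is the renewal contact process of Fontes, Marchetti, Mountford and Vares [4]. We say it *survives* if, starting from one infected site, the infection is present at all times with positive probability. Let $\lambda_c$ be the infimum of the $\lambda$ for which it survives. (An atom of $\mu$ at $0$ can be removed by conditioning, without changing $\lambda_c$.)

### Previous results

The basic question is which laws have $\lambda_c>0$.

* It was shown in [4] that $\lambda_c=0$ if $\bar\mu(t)\ge t^{-1+\varepsilon}$ for large $t$ and $\mu$ satisfies some regularity conditions.
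* Fontes, Mountford and Vares [5] proved $\lambda_c>0$ when $ET^2<\infty$. For $d=1$ they also proved it when $ET^{1+\varepsilon}<\infty$ and the hazard rate is decreasing.
* Fontes, Mountford, Ungaretti and Vares [6, Theorem 1.1] proved $\lambda_c>0$ when
$$E\big[T\exp(\theta\sqrt{\log^+T})\big]<\infty \tag{1}$$
for some $\theta>4\sqrt{d\log2}$. (The preprint of [7] quotes this with $\theta>\sqrt{8d\log 2}$, but the theorem in [6] has the larger constant.) They also gave an example with $\lambda_c=0$ in the domain of attraction of a 1-stable law.

The authors of [6] wrote: "One may be tempted to conjecture that $\lambda_c(\mu)>0$ is equivalent to $\mu$ having a finite first moment. Up until now we have not been able to find a counter-example to this statement."

They also asked when $\lambda_c<\infty$, where the difficult case is $d=1$. Santos and Vares [9] and de Carvalho and de Lima [2] proved finiteness for several classes of laws, including all non-atomic laws and all non-degenerate arithmetic laws.

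### New results

Throughout, $d\ge1$ and $D=d\log 2$. For large $u$ and $t$ put
$$f_\kappa(u)=\sqrt{8Du}\,\Big(1-\frac{\kappa}{\log^2u}\Big),\qquad \Phi_\kappa(t)=\frac1t\,e^{-f_\kappa(\log t)}.$$

**Theorem 1.**

(a) *If $\bar\mu(t)\le C\,\Phi_{1/2}(t)$ for some $C$ and all large $t$, then $\lambda_c>0$.*

(b) *If $\bar\mu(t)\ge c\,\Phi_\kappa(t)$ for some $c>0$, some $\kappa>1/2$ and all large $t$, then $\lambda_c=0$.*

Thus the first-moment conjecture fails in every dimension, for example when $\bar\mu(t)\asymp 1/(t\log^2t)$. Condition (1) guarantees $\lambda_c>0$ exactly when $\theta\ge\sqrt{8d\log2}$. The existence of a subcritical phase also depends on the dimension: if $\bar\mu(t)\asymp t^{-1}e^{-\theta\sqrt{\log t}}$ with $\theta>0$, then $\lambda_c>0$ if and only if $d\le\theta^2/(8\log 2)$.

The other half of the conjecture is true, with no regularity assumption.

**Theorem 2.**

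(a) *If $E[T(\log^+T)^d]=\infty$, and in particular if $ET=\infty$, then $\lambda_c=0$.*

(b) *For every function $\omega\ge0$ with $\omega(t)\to\infty$, there is a law with $E[T(\log^+T)^d\omega(T)]=\infty$ and $\lambda_c>0$.*

**Theorem 3.** *In every dimension, $\lambda_c<\infty$ if and only if $\mu$ is not a point mass.*

Theorem 2(b) shows that "all large $t$" in Theorem 1(b) cannot be weakened to "arbitrarily large $t$". We do not classify all laws whose tails oscillate across the threshold.

### Where the threshold comes from

The following heuristic guides the proofs. Suppose a permanently infected site needs time $t_n$ to infect a site at distance $2^n$. The infection can go twice as far once one of the roughly $2^{dn}$ sites near the midpoint has a gap of length $t_n$ between marks. This suggests $t_{n+1}\approx 1/(2^{dn}\bar\mu(t_n))$. With $\bar\mu(t)=t^{-1}e^{-f(\log t)}$ and $u_n=\log t_n$, this reads
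$$u_{n+1}-u_n\approx f(u_n)-Dn .$$
If the right side becomes very negative, long gaps are dense enough to percolate. So a subcritical phase requires an increasing solution. For $f(u)=\theta\sqrt u$, a solution $u_n\sim cn^2$ requires $2c-\theta\sqrt c+D=0$, hence $\theta^2\ge8D$. Sections 2–3 and Section 4 give matching rigorous versions of this recursion.

Some ingredients have precedents. Estimates that are uniform in the initial delays are used for extinction in [6]. A contour bound based on regeneration at marks, as in Proposition 5 below, appears in [2]. Tunnelling between favourable regions is the mechanism of [4], and of [8] for static environments.

**Notation.** We write $|\cdot|$ for the sup norm on $\mathbb Z^d$, and $\mathbf 1=(1,\dots,1)$. Let $\mathcal R=\{S_0=0,S_1,S_2,\dots\}$ be a renewal set with interarrival law $\mu$, and let $U(t)=E\,\#(\mathcal R\cap[0,t])$. The function $U$ is subadditive, and any interval of length $t$ contains on average at most $U(t)$ points of $\mathcal R$. A site is *free* on a time interval if it has no mark there. Define
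$$Q(t)=\inf_{s\ge2t}P\big(\mathcal R\cap[s,s+2t]=\emptyset\big).$$

## 2. Tools for survival

### 2.1 Crossings and reach

For $\delta\in[0,\infty)^{\mathbb Z^d}$, let $P_\delta$ be the law under which the marks at $x$ are a copy of $\delta_x+\mathcal R$. On $(0,\infty)$, our model is $P_0$.

Let $\mathcal F_s$ be generated by the arrows up to time $s$ and, at each site, by the marks up to *and including the first one in* $[s,\infty)$. The event that a site is free on $[s,s']$ then belongs to $\mathcal F_s$. By the strong Markov property for random walks, given $\mathcal F_s$, the configuration after time $s$ is a time shift of $P_{\delta'}$ for some $\mathcal F_s$-measurable $\delta'$.

For $x\le y$ coordinatewise and $x\neq y$, say that *$x\to y$ in $I$* if there are sites $x=x_0,\dots,x_n=y$ and times $t_1<\dots<t_n$ in $I$ such that:

* each $x_i-x_{i-1}$ is a standard basis vector, and there is an arrow from $x_{i-1}$ to $x_i$ at time $t_i$;
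* $x_i$ is free on $[t_i,t_{i+1}]$ for $0<i<n$.

This event involves only sites in the box with corners $x$ and $y$, and it ignores the marks at $x$ and $y$. Put
$$\pi(v,t)=\inf_\delta P_\delta\big(0\to v\text{ in }(0,t]\big).$$
For $\mathcal F_s$-measurable sites $x,y$ we have
$$P_\delta\big(x\to y\text{ in }(s,s+t]\,\big|\,\mathcal F_s\big)\ge\pi(y-x,t). \tag{2}$$
Consequently, for integers $k\ge 1$,
$$1-\pi(v,kt)\le(1-\pi(v,t))^k. \tag{3}$$

**Lemma 4.** *With the other parameters fixed, $\pi(v,t)\to1$ as $t\to\infty$ or as $\lambda\to\infty$, and $\pi(v,t)\to0$ as $|v|\to\infty$.*

*Proof.* Fix a monotone path from $0$ to $v$, with $n$ steps. For any $\delta$, with probability at least $1-nU(t)/m$ its inner sites have at most $m$ marks in $[0,t]$ in total. They are then all free on a common open interval of length $t/(m+1)$. Since arrows are independent of marks,
$$\pi(v,t)\ge\Big(1-\frac{nU(t)}m\Big)\,P\Big(\mathrm{Poisson}\big(\tfrac{\lambda t}{m+1}\big)\ge n\Big).$$
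This gives the limit in $\lambda$. It also gives $\pi(v,t)>0$, so (3) gives the limit in $t$. Finally, counting chains of arrows gives $\pi(v,t)\le(d\lambda t)^n/n!$. ∎

We use the following form of the contour argument for oriented percolation [3, §10]. Consider the vertices $(i,n)$ with $0\le i\le n$, and edges from $(i,n)$ to $(i,n+1)$ and $(i+1,n+1)$. There is an absolute constant $\varepsilon_*\in(0,1)$ such that, if a random set of *bad* vertices satisfies
$$P(\text{all vertices of }V\text{ are bad})\le\varepsilon_*^{\#V}\quad\text{for all finite }V, \tag{4}$$
then with positive probability an infinite oriented path from $(0,0)$ avoids the bad vertices. Indeed, if there is no such path then some contour occurs. There are at most $C^m$ contours of length $m$, and each forces at least $m/C$ specified vertices to be bad.

Define $\varepsilon_0$ by $(2\varepsilon_0)^{1/36}=\varepsilon_*/2$. For $\alpha\in[\frac14,\frac12]$, the *reach* $\rho_\alpha(t)$ is the largest integer $L\ge2$ such that
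$$\pi(v,t)\ge1-\varepsilon_0\quad\text{whenever }|v-L\mathbf 1|\le\lceil\alpha L\rceil ,$$
with $\rho_\alpha(t)=0$ if there is no such $L$. All these $v$ have positive coordinates. The reach is nondecreasing in $t$ and nonincreasing in $\alpha$. By Lemma 4 it is finite, and it tends to infinity as $t\to\infty$ or $\lambda\to\infty$.

### 2.2 A finite-size criterion

**Proposition 5.** *There is $K=K(d)$ such that the process survives if, for some $t>0$, we have $\bar\mu(4t)>0$ and $\rho_{1/4}(t)^d\,Q(t)\ge K$.*

*Proof.* Take $K\ge8^d$, so that $L=\rho_{1/4}(t)\ge8$. Put $h=\lfloor L/8\rfloor\ge L/16$ and $a=\lfloor L/h\rfloor\le16$. Define cubes
$$\Lambda_m=mh\mathbf 1+\{0,\dots,h-1\}^d .$$
If $x\in\Lambda_m$ and $y\in\Lambda_{m+a}\cup\Lambda_{m+a+1}$, then $|y-x-L\mathbf 1|\le2h\le L/4$, so $\pi(y-x,t)\ge1-\varepsilon_0$.

Let $s_n=(n+2)t$. To the vertex $(i,n)$ attach the cube $\Lambda_{an+i}$ and the window $[s_n,s_{n+2}]$. Call the vertex *vacant* if no site of its cube is free on its window. Let $z(i,n)$ be the lexicographically first free site of the cube, or the first site if the vertex is vacant. This site is $\mathcal F_{s_n}$-measurable. Call $(i,n)$ *blocked* unless
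$$z(i,n)\to z(i',n+1)\text{ in }(s_{n+1},s_{n+2}]\qquad\text{for both }i'=i\text{ and }i'=i+1 .$$
A vertex is bad if it is vacant or blocked. We verify (4) for a finite set $V$.

*Vacant vertices.* At least a quarter of the vertices of $V$ share a value of $n$ modulo 4. Among these, the windows attached to any one cube are at distance at least $2t$ from each other and from $0$. By restarting at the first mark in each window, we see that a given site has marks in $m$ given such windows with probability at most $(1-Q(t))^m$. Different sites are independent, so
$$P(\text{all of }V\text{ vacant})\le\exp\big(-h^dQ(t)\,\#V/4\big).$$

*Blocked vertices.* At least $\#V/18$ vertices of $V$ share a value of $i$ modulo 18. The crossings out of $(i,n)$ involve only sites with first coordinate in $[(an+i)h,(an+i+a+2)h)$, and $a+2\le18$. So, given $\mathcal F_{s_{n+1}}$, the selected vertices in row $n$ are blocked independently, each with probability at most $2\varepsilon_0$ by (2). These events belong to $\mathcal F_{s_{n+2}}$. Conditioning row by row gives
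$$P(\text{all of }V\text{ blocked})\le(2\varepsilon_0)^{\#V/18}.$$

Sum over the partitions of $V$ into a vacant part and a blocked part, and apply Cauchy–Schwarz:
$$P(\text{all of }V\text{ bad})\le\big(e^{-h^dQ(t)/8}+(2\varepsilon_0)^{1/36}\big)^{\#V}.$$
Since $h^dQ(t)\ge16^{-d}K$, this gives (4) for large $K$.

Along an infinite path of good vertices, the crossings concatenate. So for some deterministic site $z$, the following event has positive probability: a monotone chain of arrows leaves $z$ by time $4t$, meets no mark afterwards, and continues for all time. This event does not depend on the marks at $z$, and $z$ is free on $(0,4t]$ with probability $\bar\mu(4t)>0$. Hence the process survives. ∎

### 2.3 Long gaps multiply the reach

**Proposition 6.** *There is an absolute constant $C_0\ge4$ with the following property. Let $\frac14\le\alpha-\varepsilon<\alpha\le\frac12$, and suppose that $y=(\varepsilon\rho_\alpha(t))^dQ(t)$ is positive. Put $M=C_0(1+1/y)$. Then*
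$$\rho_{\alpha-\varepsilon}(M^{j-1}t)\ge j\,\rho_\alpha(t)\qquad\text{for all integers }j\ge1 .$$

*Proof.* We may assume $j\ge2$. Put $L=\rho_\alpha(t)$, $w=\lceil\alpha L\rceil$ and $h=\lfloor\varepsilon L\rfloor$. Let $v$ satisfy $|v-jL\mathbf 1|\le\lceil(\alpha-\varepsilon)jL\rceil$. The right side is at most $j(w-h)$, so we can write $v=v_1+\dots+v_j$ with $v_i\in\mathbb Z^d$ and $|v_i-L\mathbf 1|\le w-h$. Set $Z_0=\{0\}$, $Z_j=\{v\}$, and
$$Z_i=v_1+\dots+v_i+\{0,\dots,h\}^d\qquad(0<i<j).$$
For $x\in Z_{i-1}$ and $x'\in Z_i$ we have $|x'-x-L\mathbf 1|\le w$. So $x'$ exceeds $x$ in every coordinate, and $\pi(x'-x,t)\ge1/2$.

Fix $\delta$. For $s\in\{0,4t,\dots,4(j-1)t\}$ write $s_i=s+it$. For $0<i<j$, call $x\in Z_i$ *spoiled* if $\delta_x\in(s_{i-3},s_{i+1}]$. An unspoiled site of $Z_i$ is free on $[s_{i-1},s_{i+1}]$ with probability at least $Q(t)$.

Each site is spoiled for at most one $s$. So each of the $j-1$ sets $Z_i$ is more than half spoiled for at most one $s$. As there are $j$ choices of $s$, we can fix one for which no $Z_i$ is more than half spoiled.

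For $0<i<j$, let $G_i$ be the event that some site of $Z_i$ is free on $[s_{i-1},s_{i+1}]$, and let $z_i$ be the first such site. Since $h+1\ge\varepsilon L$,
$$P_\delta(G_i)\ge1-e^{-y/2}\ge(1+2/y)^{-1}.$$
Put $z_0=0$ and $z_j=v$. Let $G_j$ and $E_0$ be the sure event, and define
$$E_i=E_{i-1}\cap G_i\cap\{z_{i-1}\to z_i\text{ in }(s_{i-1},s_i]\}.$$
Because crossings are monotone, $E_{i-1}$ does not involve the marks in $Z_i$. So it is independent of $G_i$. Moreover $E_{i-1}\cap G_i$, $z_{i-1}$ and $z_i$ are $\mathcal F_{s_{i-1}}$-measurable. By (2), $P_\delta(E_i)\ge\frac12P_\delta(E_{i-1})P_\delta(G_i)$.

On $E_j$ we have $0\to v$ in $(0,5jt]$. Since $\delta$ was arbitrary,
$$\pi(v,5jt)\ge2^{-j}(1+2/y)^{-(j-1)} .$$
By (3), $\pi(v,t')\ge1-\varepsilon_0$ for $t'=5jt\,\lceil2^j(1+2/y)^{j-1}\log(1/\varepsilon_0)\rceil$. For a suitable $C_0$ we have $t'\le M^{j-1}t$ for all $j\ge2$. ∎

### 2.4 The probability of a gap

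**Lemma 7.**

(i) *If $ET<\infty$, then $Q(t)\ge c\,t\,\bar\mu(4t)$ for some $c>0$ and all large $t$.*

(ii) *If $ET=\infty$, then $\sum_kQ(4^k)=\infty$.*

(iii) *If $\mu$ is not a point mass, then $Q(t)>0$ for all small $t>0$.*

*Proof.* For $t'\ge t$, the events $\{S_n\le t,\ S_{n+1}-S_n>t'\}$ are disjoint. Hence
$$P(\text{some mark in }[0,t]\text{ is followed by a gap longer than }t')=U(t)\bar\mu(t'). \tag{5}$$
Put $\beta(t)=U(t)\bar\mu(t)$. Given $s\ge2t$, let $\sigma$ be the first mark in $[s-2t,\infty)$. There are three cases.

* If $\sigma<s-t$, restart at $\sigma$. By (5), $[s,s+2t]$ has no mark with conditional probability at least $U(t)\bar\mu(4t)$.
* If $\sigma>s+2t$, then $[s,s+2t]$ has no mark.
* Otherwise a gap longer than $t$ ends in $[s-t,s+2t]$. This has probability at most
$$\int_{(t,\infty)}E\,\#\big(\mathcal R\cap[s-t-r,s+2t-r]\big)\,\mu(dr)\le U(3t)\bar\mu(t)\le3\beta(t).$$

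Therefore
$$\beta(t)\le\tfrac16\quad\Longrightarrow\quad Q(t)\ge\tfrac12U(t)\bar\mu(4t)\ge\tfrac18\beta(4t). \tag{6}$$

(i) Here $U(t)\sim t/ET$ and $\beta(t)\to0$, so (6) applies.

(ii) Let $m(t)=E\min(T,t)$ and $\beta_k=\beta(4^k)$. Wald's identity gives $U(t)m(t)\ge t$, so
$$m(4t)\le m(t)+3t\bar\mu(t)\le m(t)(1+3\beta(t)).$$
Since $m(t)\to\infty$, we get $\sum\beta_k=\infty$. If $\beta_k\le1/6$ for all large $k$, the claim follows from (6). It also follows from (6) if $\beta_k\le1/6<\beta_{k+1}$ infinitely often.

In the remaining case $\beta_k>1/6$ for all large $k$. For large $k$ and $4^k<s\le4^{k+1}$, (5) gives
$$P(\mathcal R\cap[s,2s]=\emptyset)\ge U(4^k)\bar\mu(4^{k+2})\ge\beta_{k+2}/16\ge1/96 .$$
Thus $Q(t)\ge1/96$ for all large $t$.

(iii) Write $q(s)=P(\mathcal R\cap[s,s+2t]=\emptyset)$ for $s>0$.

Suppose first that $\mu$ has unbounded support. Then $q(s)\ge\bar\mu(s+2t)$ is bounded away from zero on bounded sets. By Blackwell's renewal theorem, $\limsup_{s\to\infty}(1-q(s))$ is at most $2t/ET$ in the non-arithmetic case, and at most $h/ET$ if $\mu$ has span $h>2t$. Both bounds are less than 1 for small $t$.

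Now suppose the support has maximum $b<\infty$. Take $t$ so small that $c_1=\mu[3t,b-3t]>0$, and put $c_2=\bar\mu(b-t)>0$. If $s\le b-3t$, then $q(s)\ge c_2$. If $b-3t<s\le b$, a first step in $[3t,b-3t]$ leads to the previous case, so $q(s)\ge c_1c_2$. If $s>b$, there is always a mark in $[s-b,s)$, and restarting at the first one gives $q(s)\ge c_1c_2$. ∎

## 3. Proofs of the survival statements

### Proof of Theorem 3

If $\mu$ is a point mass, all sites recover simultaneously and $\lambda_c=\infty$. Otherwise, by Lemma 7(iii), fix $t$ with $Q(t)>0$ and $\bar\mu(4t)>0$. Since $\rho_{1/4}(t)\to\infty$ as $\lambda\to\infty$, Proposition 5 gives survival for large $\lambda$. ∎

### Common setup for Theorems 2(a) and 1(b)

In both statements $\mu$ has unbounded support. Suppose, for a contradiction, that the process does not survive at some $\lambda>0$. By Proposition 5, $\rho_{1/4}(t)^dQ(t)<K$ for all $t$.

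Put $\varepsilon_n=1/(8n^2)$ for $n\ge1$. Let $\alpha_1=1/2$ and $\alpha_{n+1}=\alpha_n-\varepsilon_n$, so that all $\alpha_n>1/4$. Let $C_1=C_0(K+1)$. Proposition 6 and monotonicity in $t$ give, for all $n,j\ge1$,
$$0<y\le(\varepsilon_n\rho_{\alpha_n}(t))^dQ(t)\quad\Longrightarrow\quad \frac{C_1}y\ge4\ \text{ and }\ \rho_{\alpha_{n+1}}\big((C_1/y)^{j-1}t\big)\ge j\rho_{\alpha_n}(t). \tag{7}$$

### Proof of Theorem 2(a)

Write $Q_k=Q(4^k)$. By the hypothesis and Lemma 7(i) or (ii), $\sum_kk^dQ_k=\infty$. We deduce from (7) that this sum is finite.

Choose $t$ with $Q(t)>0$ and $\rho_{1/2}(t)>0$. Then (7) with $n=1$ gives $\xi>0$ such that $\rho_{\alpha_2}(4^k)\ge4\xi k$ for all large $k$. For $n\ge2$, let $k_n$ be the least positive integer such that
$$\rho_{\alpha_n}(4^k)\ge2^n\xi k\quad\text{for all integers }k\ge k_n,$$
with $k_n=\infty$ if there is none. Then $k_2<\infty$, and $k_n\to\infty$ because $\rho_{1/4}$ is finite. So every integer $l\ge k_2$ satisfies $k_n\le l<k_{n+1}$ for some $n\ge2$.

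Fix such $l$ and $n$ with $Q_l>0$, and put
$$y=(\varepsilon_n2^n\xi l)^dQ_l,\qquad H=\log_4(C_1/y)\ge1 .$$
For $k\ge l$, apply (7) with $t=4^l$ and $j=1+\lfloor(k-l)/H\rfloor$. This gives
$$\rho_{\alpha_{n+1}}(4^k)\ge2^n\xi\,l(k-l)/H .$$
If $l\ge4H$ and $k-l\ge4H$, then $l(k-l)\ge2Hk$, so the right side is at least $2^{n+1}\xi k$. Hence either $l<4H$ or $k_{n+1}\le l+4H+1$. In both cases $4H\ge\min\{l,\,k_{n+1}-l-1\}$, which means that
$$l^dQ_l\le C_1(\varepsilon_n2^n\xi)^{-d}\,4^{-\min\{l,\;k_{n+1}-l-1\}/4}.$$
The sum of this bound over $k_n\le l<k_{n+1}$ is at most $C(\varepsilon_n2^n\xi)^{-d}$, also when $k_{n+1}=\infty$. This is summable in $n$, a contradiction. ∎

### Proof of Theorem 1(b)

By Theorem 2(a) we may assume $ET<\infty$. Write $f=f_\kappa$. Since $f'(u)\to0$, Lemma 7(i) gives $c>0$ and $t_1$ such that $Q(t)\ge ce^{-f(\log t)}$ for $t\ge t_1$. Enlarge $t_1$ so that $\rho_{1/2}(t_1)\ge2$, and define
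$$y_n=c(\varepsilon_n2^n)^de^{-f(\log t_n)},\qquad t_{n+1}=C_1t_n/y_n .$$
By induction, using (7) with $j=2$, we have $\rho_{\alpha_n}(t_n)\ge2^n$ and $t_{n+1}\ge4t_n$. So $u_n=\log t_n$ tends to infinity and satisfies
$$0\le u_{n+1}-u_n=f(u_n)-Dn+O(\log n). \tag{8}$$
We show that (8) forces $\kappa\le1/2$. The argument is a discrete form of the Riccati proof of Kneser's oscillation criterion.

Write $u_n=\frac D2n^2w_n^2$ with $w_n>0$. Then $f(u_n)=2Dnw_n(1-\kappa/\log^2u_n)$, and the inequality in (8) gives $\liminf w_n\ge1/2$. Using $b-a\le(b^2-a^2)/(2a)$ for $a>0$, we get
$$(n+1)w_{n+1}-nw_n\le\frac{u_{n+1}-u_n}{Dnw_n}=2-\frac1{w_n}-\frac{2\kappa}{\log^2u_n}+O\Big(\frac{\log n}n\Big).$$
The right side is bounded above. So $w_n$ is bounded, and $\log u_n=2\log n+O(1)$. Rearranging gives
$$w_n-w_{n+1}\ge\frac1{n+1}\Big(\frac{(w_n-1)^2}{w_n}+\frac{\kappa+o(1)}{2\log^2n}\Big). \tag{9}$$
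Thus $w_n$ is eventually strictly decreasing. Its limit is 1, because $\sum1/n=\infty$. So $\zeta_n=w_n-1$ is eventually positive and decreases to $0$.

By (9), $1/\zeta_{n+1}-1/\zeta_n\ge(1-o(1))/n$. Hence $b=\liminf\zeta_n\log n$ lies in $[0,1]$. Now sum (9) from $n$ to infinity and use $\sum_{m\ge n}1/(m\log^2m)\sim1/\log n$. This gives
$$b\ge b^2+\kappa/2 .$$
Since $b-b^2\le1/4$, we get $\kappa\le1/2$, a contradiction. ∎

## 4. Extinction

We dominate the process by an independent percolation model, to which the BK inequality applies. We may assume $\bar\mu(1)>0$, by rescaling time if $\mu$ has bounded support.

### 4.1 A block model

Let $1\le\ell_0<\ell_1<\cdots$ be integers such that each $r_k=\ell_{k+1}/\ell_k$ is an integer. For $(x,j)\in\mathbb Z^d\times\mathbb Z$, the *$k$-cell* $(x,j)$ is the set $\{x\}\times[j\ell_k,(j+1)\ell_k)$. A *block of level $k$* is the union of two consecutive $k$-cells at one site. Each block of level $k$ is *open* with probability $p_k$, independently of all other blocks.

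Two sets $\{x\}\times I$ and $\{y\}\times J$ *touch* if $|x-y|\le1$ and $I\cap J\ne\emptyset$. *Clusters* are the connected components of the open blocks under this relation.

**Lemma 8.** *Suppose that $\bar\mu(\ell_0)\le\bar\mu(1)/2$ and*
$$p_0\ge2d\lambda\ell_0,\qquad p_k\ge\frac{2\ell_k\,\mu(\ell_{k-1},\ell_k]}{\bar\mu(1)}\quad(k\ge1).$$
*If all clusters are almost surely finite, then the process with rate $\lambda$ does not survive.*

*Proof.* Let $W_{x,n}$, for $(x,n)\in\mathbb Z^d\times\mathbb Z$, be independent with the law of $T$ given $T>1$. Generate the marks at $x$ as follows. At a mark at time $s$, toss a coin with success probability $\bar\mu(1)$. On success the next gap is $W_{x,\lfloor s\rfloor}$. On failure it is a fresh sample of $T$ given $T\le1$. No $W_{x,n}$ is used twice, so the marks have the correct law.

Let $N_{x,n}=\min\{k\ge0:W_{x,n}\le\ell_k\}$, and let $N$ have the same law. Then $P(N=0)\ge1/2$. Take independent Bernoulli variables $\eta_{x,n,k}$, $k\ge1$, with parameters
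$$P(N=k\mid N\le k)\le2P(N=k).$$
By a telescoping product, $\max(\{0\}\cup\{k:\eta_{x,n,k}=1\})$ has the law of $N$. So we may couple the variables so that this maximum equals $N_{x,n}$.

Extend the arrows to negative times. Open a block of level 0 if some arrow points into its first cell. Open a block of level $k\ge1$ if $\eta_{x,n,k}=1$ for some integer point $(x,n)$ of its first cell. These events are independent and have probabilities at most $p_k$. So the resulting clusters are almost surely finite.

Suppose an infection path enters $x$ by an arrow at time $s$ and stays there until time $s'$. Then $[s,s']$ lies in a gap $[S,S']$ between consecutive marks. There are two cases.

* If $S'-S\le\ell_0$, then $\{x\}\times[s,s']$ lies in the block of level 0 whose first cell contains $(x,s)$. That block is open.
* If $\ell_{k-1}<S'-S\le\ell_k$, then it lies in the block of level $k$ whose first cell contains $(x,S)$. That block is open, because $S'-S=W_{x,\lfloor S\rfloor}$.

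The blocks containing consecutive sojourns touch. Only finitely many arrows leave the initial site before it first recovers. So an infection that lasts forever would produce a cluster that is unbounded in time. ∎

### 4.2 A recursion for connection probabilities

Two cells are *connected below level $k$* if they touch, or if they are joined by a chain of successively touching open blocks of levels less than $k$.

Let $A_k(z,j)$ be the probability that the $k$-cells $(0,0)$ and $(z,j)$ are connected below level $k$. Let $B_k(z,j)$ be the probability that the same cells are connected below level $k+1$. Put
$$a_k(z)=\sum_{j}e^{|j|}A_k(z,j),\qquad b_k(z)=\sum_{j}e^{|j|}B_k(z,j).$$
Note that $a_0$ is the indicator of $\{|z|\le1\}$. We write $*$ for convolution on $\mathbb Z^d$.

**Lemma 9.** *For every $k\ge0$,*
$$b_k\le\sum_{n\ge0}(8p_k)^n\,a_k^{*(n+1)}, \tag{10}$$
$$a_{k+1}\le\min\big\{r_kb_k,\ 7+r_ke^{1-r_k}b_k\big\}. \tag{11}$$
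*If every $\|a_k\|_1$ is finite and $\sum_kp_k\|a_k\|_1<\infty$, then all clusters are almost surely finite.*

*Proof of (10).* Suppose the $k$-cells $c,c'$ are connected below level $k+1$. Take a connecting chain of distinct blocks, and let $\Gamma_1,\dots,\Gamma_n$ be its blocks of level $k$, in order. Put $c_0^+=c$ and $c_{n+1}^-=c'$. There are $k$-cells $c_i^-,c_i^+\subset\Gamma_i$ such that the events
$$\{\Gamma_i\text{ is open}\}\ \ (1\le i\le n),\qquad\{c_i^+\text{ and }c_{i+1}^-\text{ are connected below level }k\}\ \ (0\le i\le n)$$
occur on disjoint finite sets of open blocks. By the BK inequality [1], the probability of this disjoint occurrence is at most the product of the probabilities.

Given $c_i^-$, there are four choices of $(\Gamma_i,c_i^+)$, with time displacements $0,0,1,-1$. Their total weight is $2+2e<8$. Since the weight $e^{|j|}$ is submultiplicative, summing gives (10).

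*Proof of (11).* Write $r=r_k$. If two $(k+1)$-cells are connected below level $k+1$, then so are two $k$-cells contained in them, one in each. Hence
$$A_{k+1}(z,j)\le\sum_{i=0}^{r-1}\ \sum_{i'=jr}^{jr+r-1}B_k(z,i'-i).$$
For $j\ne0$ these terms have $|i'-i|\ge(|j|-1)r+1$. So $|i'-i|\ge|j|$ in all cases, which gives the first bound. For $|j|\ge2$ we have $|i'-i|\ge|j|+r-1$, while the terms $|j|\le1$ contribute at most $1+2e<7$ to $a_{k+1}$. This gives the second bound.

*Finiteness of clusters.* Since $\|a_k\|_1<\infty$, each $k$-cell is almost surely connected below level $k$ to only finitely many $k$-cells. So an infinite cluster must contain blocks of arbitrarily high level.

Fix a block $\Gamma$ and a point $o\in\Gamma$. For $k$ above the level of $\Gamma$, let $F_k$ be the event that the $k$-cell containing $o$ is connected below level $k$ to a cell of an open block of level $k$. Different levels are independent, so $P(F_k)\le2p_k\|a_k\|_1$.

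If $\Gamma$ lies in an infinite cluster, then infinitely many $F_k$ occur. To see this, follow a chain from $\Gamma$ until it first meets a block above any prescribed level. By the Borel–Cantelli lemma, this has probability zero. ∎

### 4.3 A supersolution

Let $g:[0,\infty)\to[0,\infty)$ be concave and nondecreasing. Put
$$\Delta(r)=g(2r)-g(r),\qquad\Sigma(\ell)=\sum_{x\in\mathbb Z^d}\min\{8,\ \ell e^{-g(|x|)}\}\,e^{\Delta(|x|)} .$$

**Lemma 10.** *Suppose that $\ell_0\ge4e^{g(1)}$, that $\ell_{k+1}\le e^{r_k-1}$ and $\Sigma(\ell_k)<\infty$ for all $k$, and that $\sum_k8p_k\Sigma(\ell_k)\le1/2$. Then all clusters are almost surely finite.*

*Proof.* Put $\sigma_k=8p_k\Sigma(\ell_k)$ and $\gamma_k=\frac14\prod_{i<k}(1-\sigma_i)^{-2}$. Then $\gamma_k\le1$ for all $k$. We show by induction that
$$a_k(z)\le\min\{8,\ \gamma_k\ell_ke^{-g(|z|)}\}. \tag{12}$$
This holds for $k=0$. Assume it for $k$.

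Let $z=x_0+\dots+x_n$, where $x_0$ has the largest norm. Concavity gives $g(s+r)-g(s)\le\Delta(r)$ for $s\ge r$, so
$$g(|z|)\le g(|x_0|)+\sum_{i=1}^n\Delta(|x_i|).$$
In a convolution there are $n+1$ possible positions for the largest summand. Therefore (12) yields
$$a_k^{*(n+1)}(z)\le(n+1)\,\gamma_k\ell_ke^{-g(|z|)}\,\Sigma(\ell_k)^n .$$
By (10),
$$b_k(z)\le(1-\sigma_k)^{-2}\gamma_k\ell_ke^{-g(|z|)}=\gamma_{k+1}\ell_ke^{-g(|z|)}\le\ell_k .$$
Now (11) and $\ell_{k+1}e^{1-r_k}\le1$ give (12) for $k+1$.

By (12), $\|a_k\|_1\le\Sigma(\ell_k)$, so Lemma 9 applies. ∎

### 4.4 Proof of Theorem 1(a)

Write $f=f_{1/2}$.

*Step 1: the choice of $g$.* For large $s$, with $\tau=\log s$, put
$$\zeta(\tau)=\frac1{2\tau}+\frac1{2\tau\log\tau},\qquad\phi(s)=\frac D2s^2(1+\zeta(\tau))^2 .$$
Direct computation gives
$$\zeta'+\zeta^2=-\frac1{4\tau^2}-\frac1{4\tau^2\log^2\tau},\qquad\phi'(s)=Ds(1+\zeta)(1+\zeta+\zeta'),\qquad\phi''(s)\to D .$$
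Since $\log\phi(s)=2\tau+O(1)$, we also have
$$f(\phi(s))=2Ds(1+\zeta)\Big(1-\frac1{8\tau^2}+O(\tau^{-3})\Big).$$
Hence
$$f(\phi(s))-\phi'(s)-Ds=Ds\Big(-\zeta'-\zeta^2-\frac1{4\tau^2}+O(\tau^{-3})\Big)=\frac{(1+o(1))\,Ds}{4\tau^2\log^2\tau}. \tag{13}$$

Fix a large $R$. Let $g(r)=\phi(\log_2r)$ for $r\ge R$, and extend $g$ to $[0,R]$ by its tangent line at $R$. For large $s$ we have $0<\phi''<\phi'\log2$ and $\phi'<\phi\log2$. So $g$ is increasing, concave and nonnegative.

*Step 2: an estimate for $\Sigma$.* For large $\ell$, define $s$ by $\phi(s)=\log\ell$. Since $\phi''$ is eventually positive and bounded, $\Delta(r)\le\phi'(s)+C$ for all $r\le2^s$. So the sites with $|x|\le2^s$ contribute at most $Ce^{Ds+\phi'(s)}$ to $\Sigma(\ell)$.

On the shell $2^{s+i}<|x|\le2^{s+i+1}$, $i\ge0$, we have
$$\ell e^{-g(|x|)}\le e^{-i\phi'(s)},\qquad\Delta(|x|)\le\phi'(s)+C(i+1).$$
This shell contributes at most $Ce^{Ds+\phi'(s)}e^{-i(\phi'(s)-C-D)}$. Summing over $i$ gives $\Sigma(\ell)\le Ce^{Ds+\phi'(s)}$. The right side of (13) grows faster than any multiple of $\log\phi(s)$, so
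$$\Sigma(\ell)\le e^{f(\log\ell)}(\log\ell)^{-4}\quad\text{for all large }\ell. \tag{14}$$

*Step 3: the choice of scales.* Let $\ell_k=(m!)^2$, where $m=m_0+k$ and $m_0$ is large. Then $r_k=(m+1)^2$. The conditions $\ell_0\ge4e^{g(1)}$, $\ell_{k+1}\le e^{r_k-1}$ and $\bar\mu(\ell_0)\le\bar\mu(1)/2$ all hold.

For $k\ge1$ take $p_k=2\ell_k\bar\mu(\ell_{k-1})/\bar\mu(1)$. We have $\log\ell_k-\log\ell_{k-1}=2\log m$, $\log\ell_{k-1}\ge m$ and $f'(u)=O(u^{-1/2})$. So $f(\log\ell_k)-f(\log\ell_{k-1})$ is bounded. The tail hypothesis and (14) now give
$$p_k\le Cm^2e^{-f(\log\ell_k)},\qquad p_k\Sigma(\ell_k)\le Cm^{-2},$$
with $C$ independent of $m_0$.

Fix $m_0$ so that $\sum_{k\ge1}8p_k\Sigma(\ell_k)\le1/4$. Then choose $\lambda>0$ so small that $p_0=2d\lambda\ell_0$ satisfies $8p_0\Sigma(\ell_0)\le1/4$. By Lemmas 10 and 8, the process with this rate does not survive. Hence $\lambda_c>0$. ∎

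### 4.5 Proof of Theorem 2(b)

We choose $\ell_k$ and $p_k$ recursively, starting from $\ell_0=2$. The function $a_k$ depends only on $\ell_0,\dots,\ell_k$ and $p_0,\dots,p_{k-1}$. Suppose these have been chosen and that $a_k$ decays exponentially, as $a_0$ does. Note that $\|a_k\|_1\ge1$, and put
$$p_k=\frac{2^{-k}}{16\,\|a_k\|_1}.$$
Then $8p_k\sum_za_k(z)e^{c_k|z|}<1$ for some $c_k>0$. By (10), $b_k(z)\le M_ke^{-c_k|z|}$ for some $M_k<\infty$. For any proper multiple $\ell_{k+1}$ of $\ell_k$, (11) gives
$$a_{k+1}(z)\le\min\{M_k\ell_{k+1}e^{-c_k|z|},\ 7+M_k\}.$$
So $a_{k+1}$ decays exponentially, and $\|a_{k+1}\|_1\le M_k'(\log\ell_{k+1})^d$ with $M_k'$ independent of $\ell_{k+1}$. Choose $\ell_{k+1}$ so large that $\omega(\ell_{k+1})\ge2^{k+1}M_k'$. This completes the recursion.

Let $\mu$ give mass $p_k/(2\ell_k)$ to $\ell_k$ for each $k\ge1$. Give the remaining mass, which is at least $1/2$, to $\ell_0$. Since $\sum_kp_k\|a_k\|_1<\infty$, Lemmas 9 and 8 show that $\lambda_c\ge p_0/(2d\ell_0)>0$.

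On the other hand, each atom $\ell_k$ with $k\ge1$ contributes
$$\tfrac12p_k(\log\ell_k)^d\,\omega(\ell_k)\ge\tfrac12p_k2^k\|a_k\|_1=\tfrac1{32}$$
to $E[T(\log^+T)^d\omega(T)]$. So this expectation is infinite. ∎

## References

[1] J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, *J. Appl. Probab.* 22 (1985), 556–569.

[2] G. O. de Carvalho and L. R. de Lima, Improved survival results for the one-dimensional renewal contact process, arXiv:2605.30121 (2026).

[3] R. Durrett, Oriented percolation in two dimensions, *Ann. Probab.* 12 (1984), 999–1040.

[4] L. R. G. Fontes, D. H. U. Marchetti, T. S. Mountford and M. E. Vares, Contact process under renewals I, *Stochastic Process. Appl.* 129 (2019); arXiv:1803.01458.

[5] L. R. Fontes, T. S. Mountford and M. E. Vares, Contact process under renewals II, *Stochastic Process. Appl.* 130 (2020); arXiv:1803.01460.

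[6] L. R. Fontes, T. S. Mountford, D. Ungaretti and M. E. Vares, Renewal contact processes: phase transition and survival, *Stochastic Process. Appl.* 161 (2023), 102–136; arXiv:2101.06207.

[7] M. Hilário, D. Ungaretti, D. Valesin and M. E. Vares, Results on the contact process with dynamic edges or under renewals, *Electron. J. Probab.* 27 (2022), no. 91; arXiv:2108.03219.

[8] C. M. Newman and S. B. Volchan, Persistent survival of one-dimensional contact processes in random environments, *Ann. Probab.* 24 (1996), 411–421.

[9] R. Santos and M. E. Vares, Survival of one dimensional renewal contact process, arXiv:2306.06718 (2023).
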